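\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[The conformal wave equation at critical regularity]{Sharp global well-posedness and scattering for the defocusing conformal wave equation on the hyperbolic space}
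\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the defocusing cubic wave equation on $\HH^3$ is globally well-posed and scatters for all initial data in the critical space $H^{\frac12}\times H^{-\frac12}$. No symmetry is assumed. The same result follows on $\R^3$. The proof controls high frequencies by the flux of potential energy through light cones. On $\HH^d$, $d\ge4$, we prove the critical result for the conformal equation with radial data.
\end{abstract}
\maketitle

\section{Introduction}

We consider real-valued solutions of the defocusing conformal wave equation on $\HH^d$, $d\geq3$:
\begin{equation}\label{nlw}
\left\{\begin{aligned}
&u_{tt}-\Delta_{\HH^d}u+|u|^{p-1}u=0,\qquad p=1+\tfrac4{d-1},\\
&(u,u_t)|_{t=0}=(u_0,u_1).
\end{aligned}\right.
\end{equation}
Throughout, $q=p+1=\frac{2(d+1)}{d-1}$, $\cH^s=H^s\times H^{s-1}$ and $u[t]=(u(t),u_t(t))$.

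\begin{defn}[Well-posedness]
A solution on an interval $J\ni0$ is a function $u\in L^q_{loc}(J;L^q_x)$, with $u[\cdot]\in C(J;\cH^{1/2})$, which satisfies Duhamel's formula for \eqref{nlw}. The problem is globally well-posed on a class of data if each datum has a unique solution on $\R$, depending continuously on the datum.
\end{defn}

\begin{defn}[Scattering]
A global solution scatters if there are free waves $u^\pm$ such that $u[t]-u^\pm[t]\to0$ in $\cH^{1/2}$ as $t\to\pm\infty$.
\end{defn}

\subsection{Main results}
Ma \cite{Ma2} proved global well-posedness and scattering for radial data in $\cH^{1/2+\epsilon}$, $\epsilon>0$. We reach $\epsilon=0$ in every dimension, and in dimension three we also remove the symmetry.

\begin{thm}\label{main}
Equation \eqref{nlw} is globally well-posed, and its solutions belong to $L^q(\R\times\HH^d)$ and scatter, in the following cases:
\begin{enumerate}
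\item $d=3$ and $(u_0,u_1)\in\cH^{1/2}$ is arbitrary;
\item $d\ge4$ and $(u_0,u_1)\in\cH^{1/2}$ is radial.
\end{enumerate}
In both cases, for each $\epsilon>0$ there is $C=C(d,\epsilon)$ such that
\begin{equation}\label{poly}
\|u\|_{L^q(\R\times\HH^d)}\le C\big(1+\|(u_0,u_1)\|_{\cH^{1/2+\epsilon}}\big)^{C}.
\end{equation}
\end{thm}

Since $\R\times\HH^3$ is conformally flat, the argument also settles the Euclidean problem, stated as Conjecture 1.1 in \cite{DodRIMS}.

\begin{thm}\label{euclid}
For all data in $\dot H^{1/2}(\R^3)\times\dot H^{-1/2}(\R^3)$, the solution of $u_{tt}-\Delta_{\R^3}u+u^3=0$ is global, belongs to $L^4(\R^{1+3})$, and scatters.
\end{thm}

\begin{rem}
We do not treat non-radial data when $d\ge4$. Also, at $\epsilon=0$ our bound for $\|u\|_{L^q}$ depends on the frequency profile of the data, and not only on their norm.
\end{rem}

\subsection{Review of background}
On $\R^d$ the equation is invariant under $u\mapsto\lambda^{(d-1)/2}u(\lambda t,\lambda x)$, and so is the $\dot H^{1/2}\times\dot H^{-1/2}$ norm. The problem is locally well-posed at this regularity \cite{LS} and ill-posed below it \cite{CCT}. It is in this sense that our results are sharp. The obstacle to a global theory is that the solutions have infinite energy, and no known conserved quantity controls the critical norm.

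\subsection{Review of past results}
For general data on $\R^3$, Kenig, Ponce and Vega \cite{KPV} obtained global solutions for $s>\frac34$ by Bourgain's Fourier truncation method \cite{Bou}, and Roy \cite{Roy} reached $s>\frac{13}{18}$. Su and Zhao \cite{SZ} recently treated the cubic Schr\"odinger equation for all $s>\frac12$ and suggested that the non-radial wave equation might be accessible in that range. For radial data, Dodson proved scattering at the critical regularity on $\R^3$ \cite{Dod3} and on $\R^d$, $d\ge4$ \cite{Dodd}. See \cite{Lin,Xu} for radial results outside a ball.

On hyperbolic space, Strichartz estimates and small data theory were developed in \cite{MT,AP}, and Morawetz estimates in \cite{IS,SS}. The results closest to ours are Ma's radial theorem quoted above, and Ma's theorem \cite{Ma1} for general data on $\HH^3$ with $s>\frac{182}{201}$. The endpoint $\epsilon=0$ is posed as a problem in \cite{Ma2}.

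We use several known devices: an almost conserved energy \cite{CKSTT}, long time Strichartz estimates \cite{DodLT}, frequency envelopes \cite{Tao}, and exponential frequency weights \cite{FT}. Analytic interpolation for the wave equation goes back to \cite{Str}; for weighted $L^2$ estimates with other classes of weights see \cite{CS,RV,KS}. Proposition \ref{log} plays the role of the Brezis--Gallouet inequality \cite{BG}. Our radial argument is a variant of the energy--Morawetz method of \cite{Dod3,Ma2}.

\subsection{Outline of the paper}
Section 2 collects preliminary facts. In Section 3 we show that a potential is perturbative at frequency $N$ as soon as its $L^2$ norm on every light cone is much smaller than $N^{1/2}$. For the potential $u^2$, this norm is controlled by the energy flux. Section 4 contains the Morawetz estimates.

In Section 5 we treat $d=3$. Suppose the frequencies below $N_0$ carry energy $\cE$. We show that, up to a small rough wave, the solution decays exponentially in frequency beyond $\cE\log\log N_0$. As a result the energy is almost conserved for all time, provided that $\cE\ll N_0/(\log N_0\log\log N_0)$. Every datum in $\cH^{1/2}$ meets this condition at some scale $N_0$, because $\sum 1/(j\log j)$ diverges. Section 6 treats $d\ge4$.

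\section{Preliminaries}

We write $\|\cdot\|_a$ for the norm of $L^a(\R\times\HH^d)$. We set $\Box=\partial_t^2-\Delta$, $D=\sqrt{-\Delta}$, $\rho=\frac{d-1}2$, and $\|f\|_{H^s}=\|D^sf\|_{L^2}$. The Poincar\'e inequality $\rho\|f\|_{L^2}\le\|\nabla f\|_{L^2}$ holds whenever $f\in L^a$ for some $a<\infty$.

\subsection{Strichartz estimates}
By \cite{AP} (and \cite{MT} for $d=3$), on any time interval containing $0$,
\begin{equation}\label{str}
\|u\|_q+\sup_t\|u[t]\|_{\cH^{1/2}}\lesssim\|u[0]\|_{\cH^{1/2}}+\|\Box u\|_{q'}.
\end{equation}
Since $pq'=q$, the usual local theory follows. Each datum in $\cH^{1/2}$ has a unique maximal solution. If its $L^q$ norm is finite, it is global and scatters, and the solution map is Lipschitz near that datum. Two solutions with $L^q$ norms at most $S$ satisfy
\begin{equation}\label{stab}
\|u-\tilde u\|_q\le C(S)\|u[0]-\tilde u[0]\|_{\cH^{1/2}}.
\end{equation}
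The same is true for
\begin{equation}\label{nlwV}
\Box u+u^3+Vu=0\quad\text{on }\R\times\HH^3,\qquad V\in C_c^\infty(\R\times\HH^3;\R).
\end{equation}
The potential $V$ is needed only for Theorem \ref{euclid}.

\subsection{Energy flux}
Let $\psi$ be a bounded function on $\HH^3$ with $|\nabla\psi|\le1$, and write $v|_\psi(x)=v(\psi(x),x)$. Put
\[
\cF_\psi(v)=\int_{\HH^3}\tfrac12(1-|\nabla\psi|^2)(v_t|_\psi)^2+\tfrac12|\nabla(v|_\psi)|^2+\tfrac14(v|_\psi)^4\,dx .
\]
If $v$ has finite energy and $\Box v\in L^1_{loc}L^2$, the divergence theorem gives
\begin{equation}\label{flux}
\cF_\psi(v)-\cF_{\psi'}(v)=\int_{\HH^3}\int_{\psi'(x)}^{\psi(x)}(\Box v+v^3)v_t\,dt\,dx .
\end{equation}
The linear version omits $v^4$ and $v^3$. Unbounded $\psi$ are handled by truncation and Fatou's lemma.

\subsection{Littlewood--Paley operators in time}
All our frequency projections act in $t$, and \emph{spectrum} refers to the dual variable $\tau$. The advantage is that spectra add exactly under multiplication. Fix an even cutoff $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For dyadic $N$ let $P_{\le N}=\chi(\tau/N)$, $P_{>N}=1-P_{\le N}$, $P_N=P_{\le N}-P_{\le N/2}$, and write $f_{\le N}=P_{\le N}f$, and so on. These operators are bounded in every norm below, as those norms are invariant under time translation. On free waves $P_{\le N}=\chi(D/N)$. If the spectrum of $f$ lies in an interval of length $K$, Bernstein's inequality reads
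\begin{equation}\label{bern}
\big\|\sup_t|f|\big\|_{L^a_x}\lesssim K^{1/a}\|f\|_a .
\end{equation}

\section{Estimates on light cones}

In this section $d=3$ and $N$ is large. A \emph{cone} $\cC$ is a graph $t=t_0\pm\dist(x,x_0)$, equipped with the measure $dx$. We regard $f|_\cC$ as a function on $\HH^3$, and denote by $\cC^h$ the union of the time translates of $\cC$ by at most $h$. Fix a parameter $\theta\in(0,1]$ and define
\begin{gather*}
\|f\|_{\cY^a}=\max\Big(\sup_\cC\|f\|_{L^a(\cC)},\ \theta^{1/a}\|f\|_a\Big),\qquad
\cG(f)=\sup_\cC\|\nabla(f|_\cC)\|_{L^2},\\
\|f\|_{Y_N}=\sup_\cC\|f\|_{L^4(\cC^{1/N})},\qquad
\|\phi\|_{X_N}=\sup_{\|f\|_{Y_N}\le1}\|f\phi\|_2+N^{1/2}\|\phi\|_{L^\infty L^2}.
\end{gather*}
Let $\|F\|_{X_N'}=\sup\{\iint|F\phi|:\|\phi\|_{X_N}\le1\}$. The spaces $\cY^a$ obey H\"older's inequality, and
\begin{equation}\label{emb}
\|f\|_{Y_N}\lesssim\min\big(\|f\|_4,N^{-1/4}\|f\|_{\cY^4}\big),\quad
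\|\phi\|_4\le\|\phi\|_{X_N},\quad \|F\|_{X_N'}\le\|F\|_{4/3}.
\end{equation}

Let $T_\pm$ be the retarded and advanced inverses of $\Box$, and $T=\frac12(T_++T_-)$. After Fourier transform in $t$, for $|\tau|>1$, the operator $T_\pm$ has the resolvent kernel
\[
\frac{e^{\mp i\mu r}}{4\pi\sinh r},\qquad \mu=\tau\sqrt{1-\tau^{-2}},\quad r=\dist(x,x').
\]
Let $T^0$ be the analogue of $T$ for $\Box-1$. Its kernel is $\cos(\tau r)/(4\pi\sinh r)$. We say that $f$ \emph{has frequency $N$} if its spectrum lies in $N/8\le|\tau|\le8N$. Fix an even cutoff $\beta$ supported in $\frac1{16}\le|\tau|\le16$ and equal to $1$ on $\frac18\le|\tau|\le8$. Put $T_N=\beta(\tau/N)T$ and $T^0_N=\beta(\tau/N)T^0$.

\subsection{Weighted Strichartz estimates}

\begin{lem}\label{ws}
Let $F\in L^{4/3}$.
\begin{enumerate}
\item If $F$ and the free wave $w$ have frequency $N$, then $\phi=w+TF$ satisfies
\[\|\phi\|_{X_N}+N^{-1/2}\cG(\phi)\lesssim\|w[0]\|_{\cH^{1/2}}+\|F\|_{X_N'}.\]
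\item $\|T_NF\|_4\lesssim N^{-1/2}\|F\|_{\cY^{4/3}}^{2/3}\|F\|_{4/3}^{1/3}$.
\item $\|(T_N-T_N^0)F\|_4\lesssim N^{-1}\|F\|_{4/3}$.
\item If $F$ vanishes on $\cC^{\log^2N}$, then $\|T_NF\|_{L^4(\cC)}\lesssim N^{-20}\|F\|_{4/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j\in\{1,2\}$ and $\nu=\tau+\vartheta(\mu-\tau)$ with $0\le\vartheta\le1$. For $0\le\Re\zeta\le2$ consider the operator $S_\zeta$ with kernel
\[
\beta(\tau/N)\frac{r^{j\zeta-1}e^{\mp i\nu r}}{\Gamma(j\zeta)\sinh r}.
\]
To justify interpolation one inserts a factor $e^{-\delta r}$ and lets $\delta\downarrow0$. We suppress factors $e^{C|\zeta|}$. The spherical transform of the kernel is
\[
\frac{2\pi}{i\lambda}\beta(\tau/N)\big[(0+i(\pm\nu-\lambda))^{-j\zeta}-(0+i(\pm\nu+\lambda))^{-j\zeta}\big].
\]
For $\Re\zeta=0$ this is $O(N^{-1})$; use the mean value theorem when $\lambda<|\nu|/2$. Hence $\|S_\zeta\|_{L^2\to L^2}\lesssim N^{-1}$. For $\Re\zeta=2$ we integrate by parts in $\tau$, noting that $\mu-\tau$ is a symbol of order $-1$. The spacetime kernel $K_\zeta$ then satisfies
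\begin{equation}\label{ker}
|K_\zeta|\lesssim_n Ne^{-r/2}\jp{N(|t-t'|-r)}^{-n}\qquad\text{for all }n.
\end{equation}
Thus $\int|K_\zeta(z,z')||g(z')|^4dz'\lesssim N\|g\|_{Y_N}^4$, and likewise with $z,z'$ exchanged. By Cauchy--Schwarz, pairing $g(z')$ with $h_1(z)$ and $f(z)$ with $h_2(z')$,
\[
\iint|f^2h_1|(z)\,|K_\zeta(z,z')|\,|g^2h_2|(z')\,dz\,dz'\lesssim N\|f\|_{Y_N}^2\|g\|_{Y_N}^2\|h_1\|_2\|h_2\|_2 .
\]
Apply Stein's interpolation theorem to $|f|^\zeta S_\zeta|g|^\zeta$ on $L^2$, and to $S_\zeta|g|^{2\zeta}$ between $L^2$ and $L^\infty$. We get
\begin{equation}\label{w2}
\|fS_1(gh)\|_2\lesssim\|f\|_{Y_N}\|g\|_{Y_N}\|h\|_2,\qquad
\|S_1(|g|^2h)\|_4\lesssim\|g\|_{Y_N}^2\|h\|_4 .
\end{equation}

The second estimate, with $j=\vartheta=1$ and $g=|F|^{1/3}$, gives (2). The first, with $j=2$, gives (3), because
\[\cos\mu r-\cos\tau r=(\tau-\mu)\int_0^1r\sin\nu r\,d\vartheta.\]
For (4), note that $S_\zeta:L^2\to L^2(\cC)$ is bounded for $\Re\zeta=0$ by \eqref{bern}. For $\Re\zeta=2$, \eqref{ker} is $O(N^{-40})$ when $|t-t'|+r\ge\log^2N$. Interpolate again.

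For (1), call $G$ an atom if either $G=gh$ with $\|g\|_{Y_N}\|h\|_2\le1$, or $\|G\|_{L^1L^2}\le N^{1/2}$. The $X_N$ norm is comparable to the supremum of the pairings with atoms. Let $\phi=\beta(\tau/N)T_\pm G$. If $G$ is of the first kind, \eqref{w2} bounds the first part of $\|\phi\|_{X_N}$. It also gives $\iint|\Box\phi||\phi_t|\lesssim N$, so $\phi$ has energy $O(N)$, which bounds the second part. If $G$ is of the second kind, the first part is bounded by duality with what was just proved, and the second by the energy inequality. So $\|\phi\|_{X_N}\lesssim1$ for every atom. Since $T_\pm^*=T_\mp$, duality gives $\|T_\pm F\|_{X_N}\lesssim\|F\|_{X_N'}$. The bound for $w$ is dual to the bound for the final energy of $\phi$. Finally, the linear version of \eqref{flux} gives $\cG(w)\lesssim\|w[0]\|_{\cH^1}$ and, by density,
\[\cG(T_\pm F)^2\lesssim\iint|F||\partial_tT_\pm F|\lesssim N\|F\|_{X_N'}^2.\qedhere\]
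\end{proof}

\subsection{An estimate from cones to cones}

\begin{prop}\label{log}
Let $F\in\cY^{4/3}$ have frequency $N$, and let $\theta\ge N^{-10}$. For every $K\ge100$,
\begin{equation}\label{logest}
\|TF\|_{\cY^4}\lesssim\Big(\frac{\log K}N\Big)^{1/2}\|F\|_{\cY^{4/3}}+\mathbf 1_{K<N}\Big(\frac{\log N}{KN}\Big)^{1/4}\cG(TF).
\end{equation}
\end{prop}

We treat separately the sources near the target cone and those far from it. By symmetry, take $\cC=\{t=r\}$, where now $r=\dist(x,o)$ and $o$ is the origin. Fix an even smooth $\chi_0\ge0$ of integral one, supported in $[-\frac1{20},\frac1{20}]$, and put
\[
\kappa_0(t)=N^{-1}\chi_0(Nt),\qquad\kappa=\kappa_0''-\tfrac14\kappa_0 .
\]
Then $\beta(\tau/N)/\hat\kappa(\tau)$ is the Fourier transform of a function with $L^1$ norm $O(1)$. Convolutions below are in $t$.

\begin{lem}[Near sources]\label{near}
Suppose $\|F\|_{L^{4/3}(\cC')}\le1$ for all cones $\cC'$, and $\iint|F|^{4/3}\le m\le N$. For $100/N\le\sigma\le1$,
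\[
\|\kappa*T^0F\|_{L^4(\cC)}^2\lesssim N^{-1}\big(\log(N\sigma)+(m/\sigma)^{1/2}\big).
\]
\end{lem}

\begin{proof}
Let $Q(z,z')=2\cosh(t-t')-2\cosh\dist(x,x')$. Let $\cR_\zeta$ have the kernel $Q_+^{\zeta-2}/(\Gamma(\zeta)\Gamma(\zeta-1))$, continued analytically in $\zeta$. Then $\cR_1=4\pi T^0$. View $\HH^3$ as the unit hyperboloid in $\R^{1+3}$ and put $Z=e^tx$. The Minkowski square of $Z-Z'$ is $e^{t+t'}Q$, and $dZ=e^{4t}dt\,dx$. Hence $\cR_\zeta$ is a constant multiple of
\[4^\zeta e^{(2-\zeta)t}(\Box_+^{-\zeta}+\Box_-^{-\zeta})e^{-(2+\zeta)t},\]
where $\Box_\pm^{-\zeta}$ are the Riesz potentials on $\R^{1+3}$, with symbols $(|\xi|^2-(\tau\mp i0)^2)^{-\zeta}$ \cite{Riesz}. So $\cR_\zeta$ is locally bounded on $L^2$ for $\Re\zeta\ge0$, and bounded on $L^2$ for $\Re\zeta=0$. We again suppress factors $e^{C|\zeta|}$.

We apply Stein interpolation to $\kappa*\cR_\zeta F_\zeta$, where $F_\zeta=|F|^{(\zeta-1)/3}F$.

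Let $\Re\zeta=2$ and $R=\dist(x,x')$. The kernel of $\cR_\zeta$ is bounded, and its second $t$-derivative is $O(1+(|t-t'|-R)^{-2})$ off the cone. So the kernel of $\kappa*\cR_\zeta$ is $O(\jp{N(|t-t'|-R)}^{-2}+N^{-2})$. This gives $\|\kappa*\cR_\zeta F_\zeta\|_\infty\lesssim N^{-1}$.

Let $\Re\zeta=0$ and $f=F_\zeta$. Since $\|\kappa\|_{L^2}\lesssim N^{1/2}$, it remains to show that
\begin{equation}\label{L2}
\|\cR_\zeta f\|_{L^2(\cC^{1/N})}\lesssim N^{-1/2}\big(\log(N\sigma)+(m/\sigma)^{1/2}\big).
\end{equation}
We use coordinates in which $\cC$ lies in a null plane. Write $x=(x_0,x_1,x_\perp)$, $A=e^t-x_0-x_1$, $B=x_0-x_1-e^{-t}$, and
\[
\varphi=\frac AB,\qquad\xi=-\frac{x_0-x_1+e^{-t}}{2B},\qquad y=\frac{x_\perp}B .
\]
These are injective coordinates off the null set $\{B=0\}$. Using $x_0^2-x_1^2-|x_\perp|^2=1$ one finds
\[
Q=BB'\big[(\varphi-\varphi')(\xi-\xi')-|y-y'|^2\big],\qquad dt\,dx=\tfrac12B^4\,d\varphi\,d\xi\,dy .
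\]
For fixed $s\ne0$, take the Fourier transform of $(\pm(s\xi-|y|^2))_+^{\zeta-2}/\Gamma(\zeta-1)$, first in $\xi$ and then in $y\in\R^2$. If $k$ is dual to $\xi$, the first step gives a constant of size $|s|^{-2}|k|$ times $e^{-ik|y|^2/s}$. The second contributes a factor of modulus $\pi|s/k|$. Convolution with this distribution therefore has norm $O(|s|^{-1})$ on $L^2(d\xi\,dy)$. Splitting according to the signs of $B$ and $B'$, we obtain
\begin{equation}\label{off}
|\jp{\cR_\zeta f_1,f_2}|\lesssim\iint\frac{f_1^*(\varphi')f_2^*(\varphi)}{|\varphi-\varphi'|}\,d\varphi\,d\varphi'
\end{equation}
whenever the supports of $f_1,f_2$ are separated in $\varphi$. Here $f_j^*(\varphi)^2d\varphi$ is the image of $|f_j|^2dt\,dx$ under $\varphi$.

Let $z_b=(b,(\cosh b,\sinh b,0))$. Then $Q(z,z_b)=e^{-b}A-e^bB$, so $\{\varphi=e^{2b}\}$ lies on the two cones with vertex $z_b$. If $J\subset[\frac12,2]$ is an interval, $\{\varphi\in J\}$ is thus within $O(|J|)$ of two cones. It follows that $f^*\lesssim1$ on $[\frac12,2]$. Moreover $\int(f^*)^2\le m$. Use $L^2$ boundedness for the part of $f$ with $|\varphi-1|\le72/N$, and \eqref{off} for the rest. This gives
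\[
\|\cR_\zeta f\|_{L^2(|\varphi-1|\le36/N)}\lesssim N^{-1/2}\Big(1+\int_{|\varphi'-1|>72/N}\frac{f^*(\varphi')}{|\varphi'-1|}d\varphi'\Big),
\]
which is bounded by the right side of \eqref{L2}; split the integral at $|\varphi'-1|=\sigma/2$.

Finally, $\varphi-1=Q(z,z_0)/B$ and $B=\sinh t-x_1-\frac12Q(z,z_0)$. For small $h$, the set $\{|t-r|\le h,\ t\ge h,\ x_1\le0\}$ is therefore contained in $\{|\varphi-1|\le12h\}$. With $h=1/N$, this set and its reflection cover $\cC^{1/N}\cap\{t\ge1/N\}$. The rest of $\cC^{1/N}$ is covered in the same way with $h=3/N$, using a vertex $(-1,\tilde o)$ with $\dist(o,\tilde o)=1$. This proves \eqref{L2}.
\end{proof}

\begin{lem}[Far sources]\label{far}
Suppose $\|F\|_{L^{4/3}(\cC')}\le1$ for all cones $\cC'$, and $F$ vanishes where $||t|-r|\le\sigma$, with $100/N\le\sigma\le1$. For functions $G$ on $\HH^3$,
\[
\Big|\int(\kappa*T^0F)|_\cC\,G\,dx\Big|\lesssim N^{-1}\Big(\frac{\log N}\sigma\Big)^{1/4}\big(\|\nabla G\|_{L^1}+\|G\|_{L^1}\big).
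\]
\end{lem}

\begin{proof}
Put $R=\dist(x,x')$, $r'=\dist(o,x')$ and $\Phi=r\mp R$. We must estimate, for each sign,
\[
\iint F(t',x')\int\frac{\kappa(\Phi-t')}{\sinh R}G(x)\,dx\,dx'dt'.
\]
For fixed $x$, the point $(t',x')$ lies within $1/N$ of a cone with vertex $(r,x)$. Let $R_0=2\log N$. Since $\|1/\sinh R\|_{L^4(R\ge R_0)}\lesssim N^{-1}$, H\"older's inequality allows us to replace $G$ by $H=\chi(R/R_0)G$ at the cost $O(N^{-1}\|G\|_{L^1})$.

Now fix $(t',x')$. As coordinates for $x$ use $\Phi$, $\Psi=r\pm R$, and the angle $\vartheta$ around the geodesic through $o$ and $x'$. They are orthogonal, the boundary of the range of $\Phi$ lies in $\{|\Phi|=r'\}$, and
\[
dx=\frac{\sinh r\sinh R}{2\sinh r'}\,d\Phi\,d\Psi\,d\vartheta .
\]
On the support of the integrand $||\Phi|-r'|\ge\sigma/2$, and hence $r,R\ge\sigma/4$. Since $r=(\Phi+\Psi)/2$, the choice of $\kappa$ gives
\[
\kappa(\Phi-t')\sinh r=\partial_\Phi\big[\kappa_0'(\Phi-t')\sinh r-\tfrac12\kappa_0(\Phi-t')\cosh r\big].
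\]
The bracket is $O(\sinh r)$. We integrate by parts in $\Phi$, with no boundary terms. With $\alpha=|\nabla\Phi|$, the inner integral is at most a constant times
\[
\int\frac{|\nabla G|+|G|}{\alpha\sinh R}\,\mathbf 1_{|\Phi-t'|\le1/N}\,\mathbf 1_\Omega\,dx,\qquad
\Omega=\{||\Phi|-r'|\ge\sigma/2,\ R\le2R_0\}.
\]
By the law of cosines, and because $\min(r',|\Phi|)\ge|r-R|$, on $\Omega$ we have
\[
\alpha^2=\frac{2|\cosh r'-\cosh\Phi|}{\sinh r\sinh R}\gtrsim\frac{\sigma\sinh(|r-R|+\sigma)}{\sinh r\sinh R}.
\]
In polar coordinates centered at $x$, $dx'=\sinh^2R\,dR\,\alpha\,d\alpha\,d\vartheta$. Therefore
\begin{align*}
\int_\Omega\frac{dx'}{(\alpha\sinh R)^4}&\lesssim\frac1\sigma\int_{\sigma/4}^{2R_0}\frac{\sinh r\,dR}{\sinh R\,\sinh(|r-R|+\sigma)}\\
&\le\frac1\sigma\int_{\sigma/4}^{2R_0}\big(\coth R+\coth(|r-R|+\sigma)\big)dR\lesssim\frac{\log N}\sigma .
\end{align*}
H\"older's inequality in $(t',x')$, for fixed $x$, finishes the proof.
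\end{proof}

\begin{proof}[Proof of Proposition \ref{log}]
Normalize $\|F\|_{\cY^{4/3}}=1$. Lemma \ref{ws}(2) gives $\theta^{1/4}\|TF\|_4\lesssim N^{-1/2}$. Let $\phi=(TF)|_\cC$, which lies in $L^4$ by \eqref{bern}. Let $F_1$ be the restriction of $F$ to $\cC^{\log^2N}$, and $F_2=(\beta(\tau/N)/\hat\kappa)F_1$. By Lemma \ref{ws}(3), (4) and \eqref{bern},
\[
\|\phi-(\kappa*T^0F_2)|_\cC\|_{L^4}\lesssim N^{-1/2}.
\]
Also $\|F_2\|_{\cY^{4/3}}\lesssim1$ and $\iint|F_2|^{4/3}\lesssim\log^2N$. If $K\ge N$, Lemma \ref{near} with $\sigma=1$ gives the claim.

If $K<N$, take $\sigma=K/N$. Apply Lemma \ref{near}, with $m\sim\sigma$, to the part of $F_2$ in $\{||t|-r|\le\sigma\}$. Apply Lemma \ref{far}, with $G=|\phi|^2\bar\phi$, to the rest. By Poincar\'e's inequality $\|G\|_{L^1}+\|\nabla G\|_{L^1}\lesssim\|\phi\|_{L^4}^2\cG(TF)$, so
\[
\|\phi\|_{L^4}^4\lesssim\Big(\frac{\log K}N\Big)^{1/2}\|\phi\|_{L^4}^3+N^{-1/2}\Big(\frac{\log N}{KN}\Big)^{1/4}\cG(TF)\|\phi\|_{L^4}^2 .
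\]
This implies \eqref{logest}.
\end{proof}

\section{Morawetz estimates}

In this section $v[\cdot]\in C([t_1,t_2];\cH^1)$, $\cN\in L^1L^2$, and integrals are over $[t_1,t_2]\times\HH^d$. The multiplier computations extend to this class by density. The first estimate is of the type found in \cite{IS,SS,Ma1}.

\begin{lem}\label{mor}
If $d=3$ and $\Box v+v^3=\cN$, then
\[
\iint v^4\lesssim\|v[t_1]\|_{\cH^1}^2+\|v[t_2]\|_{\cH^1}^2+\iint|\cN|(|\nabla v|+|v|).
\]
\end{lem}

\begin{proof}
Let $a$ be a Busemann function, so that $|\nabla a|=1$, $\Delta a=2$ and $\nabla^2a\ge0$. With $\Lambda v=\nabla a\cdot\nabla v+v$,
\[
-\frac d{dt}\int v_t\Lambda v=\int\nabla^2a(\nabla v,\nabla v)+\tfrac12v^4-\cN\Lambda v.\qedhere
\]
\end{proof}

In particular, solutions of \eqref{nlwV} with data in $\cH^1$, which are global and bounded in $\cH^1$ by the energy inequality, belong to $L^4(\R\times\HH^3)$.

Now let $d\ge4$, so that $\rho>1$. For $N\ge2$ put $\omega(r)=\min(1,Nr)^{1-1/\rho}$, and write $|\partial v|^2=v_t^2+v_r^2$.

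\begin{lem}\label{radmor}
Let $v$ be radial with $\Box v+\omega|v|^{p-1}v=\cN$, and put
\[
\cM=\sup_t\int\Big(\frac{|\partial v|^2}2+\frac{\omega|v|^q}q\Big)dx+\iint|\cN|\big(|\partial v|+|v|\coth r\big).
\]
Then, uniformly in $0<R\le\frac12$,
\[
\iint\omega\coth r\,|v|^q+\frac{\cosh r}{\sinh^3r}v^2+\frac{e^{-r/R}}R|\partial v|^2\lesssim\cM .
\]
\end{lem}

\begin{proof}
The function $f=v\sinh^\rho r$ satisfies
\[
f_{tt}-f_{rr}+\rho^2f+\frac{\rho(\rho-1)f+\omega|f|^{p-1}f}{\sinh^2r}=\cN\sinh^\rho r .
\]
Multiply by $b(r)f_r$, where $0\le b\le1$. Using Hardy's inequality at $t_1$ and $t_2$, we find
\[
\iint\frac{b'}2(f_t^2+f_r^2-\rho^2f^2)-\frac{\rho(\rho-1)}2\Big(\frac b{\sinh^2r}\Big)'f^2-\Big(\frac{b\,\omega}{\sinh^2r}\Big)'\frac{|f|^q}q\,dr\,dt\lesssim\cM .
\]
Since $\omega'/\omega\le1/r$, the choice $b=1$ bounds the first two terms in the lemma. Next take $b=1-e^{-r/R}$. Then $b'/b\le1/r$, so the last two terms above are nonnegative. Since $b'\coth^2r\lesssim\cosh r/\sinh^3r$, the terms in $f^2$ are already controlled. This bounds the third term.
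\end{proof}

\section{Global well-posedness and scattering when $d=3$}

We work with \eqref{nlwV}. Let $\eta>0$ be a small absolute constant, and let $N_0$ be a dyadic number, large in terms of $\eta$ and $V$. Implicit constants do not depend on $\eta$, $N_0$ or $V$. Let $L$ be the dyadic number with $L\le N_0/(10^4\log N_0)<2L$, and set
\[
\cE=\frac{\eta^4L}{\log\log N_0},\quad\theta=N_0^{-4},\quad c=\Big(\frac\cE{N_0}\Big)^{1/2},\quad
c_N=\begin{cases}(\cE/N)^{1/2},&N\le N_0,\\ c\,(N/N_0)^{1/20},&N\ge N_0.\end{cases}
\]
Thus $c^2\sim\eta^4/(\log N_0\log\log N_0)$, and $c^{1/2}\le(\cE/L)^{1/4}\le\eta$. For dyadic $M\ge1$ let $a_M=\|\mathbf 1_{[M,2M)}(D)u[0]\|_{\cH^{1/2}}$.

\begin{prop}\label{core}
Let $u$ solve \eqref{nlwV} with $u[0]\in\cH^1$, and suppose that
\begin{equation}\label{data}
\sup_M\min\Big(\frac M{N_0},\frac{N_0}M\Big)^{1/20}a_M\le\eta c,\qquad\sum_{M\ge N_0/4}a_M^2\le\eta^4 .
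\end{equation}
Then $\|u\|_4\lesssim N_0$.
\end{prop}

We first deduce the theorems.

\begin{proof}[Proof of Theorem \ref{main} for $d=3$]
Let $u[0]\in\cH^{1/2}$, and denote the supremum in \eqref{data} by $\tilde a_{N_0}$. Then $\sum_j\tilde a_{2^j}^2\lesssim\sum a_M^2<\infty$. Since $\sum1/(j\log j)=\infty$,
\[
\liminf_{j\to\infty}\ j\log j\;\tilde a_{2^j}^2=0 .
\]
So \eqref{data} holds for arbitrarily large $N_0$. Fix one. The data $\mathbf 1_{D\le n}u[0]$ also satisfy \eqref{data}. By Proposition \ref{core} and \eqref{stab}, their solutions converge in $L^4$ to a global solution with $\|u\|_4\lesssim N_0$. This applies to every $V$. If $\|u[0]\|_{\cH^{1/2+\epsilon}}\le A$, then $a_M\le AM^{-\epsilon}$ and $\tilde a_N\le AN^{-\min(\epsilon,1/20)}$. So $N_0$ can be taken polynomial in $A$, which gives \eqref{poly}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
The conformally coupled cubic equation and the integral $\iint u^4$ are conformally invariant. The Penrose transform sends $\dot H^{1/2}\times\dot H^{-1/2}(\R^3)$ to $H^{1/2}\times H^{-1/2}(\mathbb S^3)$, and $\R^{1+3}$ into a bounded part of $\R\times\mathbb S^3$. So it suffices to show that solutions of $u_{tt}-\Delta_{\mathbb S^3}u+u+u^3=0$, which have the same local theory, are global.

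Suppose the maximal time $t^*$ is finite. Then $u\notin L^4([t_0,t^*)\times\mathbb S^3)$, where $t_0=t^*-\delta$ and $\delta$ is small. This slab is covered by the domains of dependence of finitely many balls of radius $2\delta$ in $\{t=t_0\}$. Let $r$ be the distance to the center of one of them. The map
\[\tan\tfrac12(t-t_0\pm r)=\tanh\tfrac12(\tilde t\pm\tilde r)\]
sends a neighborhood of the corresponding domain conformally onto a bounded subset of $\R\times\HH^3$, and $\{t=t_0\}$ into $\{\tilde t=0\}$. There the equation becomes $\Box u-u+u^3=0$. Cut off the transformed data outside the ball, and solve \eqref{nlwV} with $V=-1$ on that subset. By the preceding proof the solution is in $L^4$. By finite speed of propagation it agrees with the transform of $u$ on the domain of dependence. Hence $u$ is in $L^4$ on the slab, a contradiction.
\end{proof}

The rest of this section proves Proposition \ref{core}.

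\subsection{The bootstrap}
Put $F=u^3+Vu$, and let $u_{lin}$ be the free wave with data $u[0]$. Duhamel's formula can be written as
\begin{equation}\label{duh}
u=w-TF,\qquad w=u_{lin}-\frac12\int_\R\sgn(t')\frac{\sin((t-t')D)}DF(t')\,dt' .
\end{equation}
Letting $t\to\pm\infty$ shows that $w=\frac12(u^++u^-)$.

Let $\Pi_k=\pi_0(\tau/L-k)$, $k\in\mathbb Z$, be a smooth partition of unity, with $\pi_0$ even and supported in $[-1,1]$. Define
\[
\|U\|_\cA=\sum_ke^{|k|}\|\Pi_kU\|_{\cY^4},\qquad
\|W\|_\cX=\eta^{-1}\|W\|_4+\sup_{N\ge L}c_N^{-1}\|W_N\|_{X_N},
\]
where $W$ is required to have spectrum in $|\tau|\ge L$. Since spectra add,
\begin{equation}\label{alg}
\|U_{>N}\|_{\cY^4}\lesssim e^{-N/L}\|U\|_\cA,\qquad\sum_ke^{|k|}\|\Pi_k(U^3)\|_{\cY^{4/3}}\lesssim\|U\|_\cA^3 .
\end{equation}
Write $I=P_{\le N_0}$ and $v=Iu$, and consider the norm
\[
\Theta(u)=\cE^{-1/4}\|Iu\|_{L^\infty L^4}+\inf_{u=U+W}\big(\cE^{-1/4}\|U\|_\cA+\|W\|_\cX\big).
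\]
We shall prove that, under \eqref{data},
\begin{equation}\label{boot}
\Theta(u)<1\quad\Longrightarrow\quad\Theta(u)\lesssim\eta^{1/4}\ \text{ and }\ \|u\|_4\lesssim N_0 .
\end{equation}
This suffices. Indeed, let $u^\lambda$ be the solution with data $\lambda u[0]$, $0\le\lambda\le1$. It lies in $L^4$ and depends continuously on $\lambda$ there. Split $u^\lambda-u^{\lambda'}$ by $P_{\le L}+P_{>L}$, and use \eqref{bern}, \eqref{duh}, Lemma \ref{ws}(1) and $c_N\ge c$. This shows that $\Theta(u^\lambda)$ is continuous. It vanishes at $\lambda=0$, so by \eqref{boot} it stays below $1$.

From now on, fix $u=U+W$ with $\|U\|_\cA\le\cE^{1/4}$ and $\|W\|_\cX\le1$, and assume $\|v\|_{L^\infty L^4}\le\cE^{1/4}$. By \eqref{alg} and the choice of $L$,
\begin{equation}\label{tail}
\|U_{>N/32}\|_4+\|(U^3)_{>N/32}\|_{4/3}\le N^{-10}\qquad(N\ge N_0).
\end{equation}
By \eqref{bern}, $\|\sup_t|IW|\|_{L^4_x}\lesssim\sum_{L\le M\le N_0}M^{1/4}c_M\lesssim\cE^{1/4}$. Together with \eqref{emb} and \eqref{tail}, this gives
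\begin{equation}\label{size}
\|v\|_{\cY^4}+\|U\|_{L^\infty L^4}\lesssim\cE^{1/4},\qquad\|U\|_{Y_N}+\|W\|_{Y_N}\lesssim\eta\quad(N\ge L).
\end{equation}
Also $Vu$ is supported in a fixed compact set, and
\begin{equation}\label{pot}
\|Vu\|_4\le C_V\cE^{1/4}.
\end{equation}
We will repeatedly use the following consequence of \eqref{emb}:
\begin{equation}\label{bil}
\|gW_M\|_2\lesssim M^{-1/4}c_M\|g\|_{\cY^4}.
\end{equation}

\subsection{Nonlinear estimates}

\begin{lem}\label{multi}
For $N\ge L$,
\[
\|P_N(W^3)\|_{X_N'}\lesssim\eta^2c_N,\qquad\|P_N(F-U^3-W^3)\|_{X_N'}\lesssim\eta(\cE/N)^{1/4}c_N .
\]
\end{lem}

\begin{proof}
Test against $\phi$ with spectrum in $N/2\le|\tau|\le2N$ and $\|\phi\|_{X_N}\lesssim1$. Then $\|\phi\|_{\cY^4}\lesssim N^{1/4}$. Split $U$ and $W$ at frequency $n=N/32$. Products of three low frequency factors are orthogonal to $\phi$. By \eqref{bil}, the remaining terms of $W^3$ contribute at most a constant times
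\[
\|\phi W_{>n}\|_2\|W\|_4^2\lesssim\eta^2\sum_{M>n}(N/M)^{1/4}c_M\lesssim\eta^2c_N .
\]
Each remaining term of $u^3-U^3-W^3$ has the form $fU'W_{>n}$ or $fU_{>n}W_{\le n}$. Here $U'$ is a piece of $U$, and $f$ is a piece of $U$ or $W$. We have $\|\phi f\|_2\lesssim\eta$ by \eqref{size}, while \eqref{bil} and \eqref{alg} give
\begin{gather*}
\|U'W_{>n}\|_2\lesssim(\cE/N)^{1/4}c_N,\\
\|U_{>n}W_{\le n}\|_2\lesssim e^{-n/L}(\cE/L)^{3/4}\lesssim(\cE/N)^{3/4}\le(\cE/N)^{1/4}c_N .
\end{gather*}
Finally $\iint|\phi Vu|\le C_VN^{-1/2}\cE^{1/4}$, which is acceptable because $c$ is only logarithmically small.
\end{proof}

The next lemma handles terms concentrated near $t=0$.

\begin{lem}\label{zero}
If $N\ge N_0$ and $\|\sup_t\jp{Nt}^2|\Gamma|\|_{L^4_x}\lesssim N^{1/4}$, then
\[
\iint|\Gamma||F|\lesssim\eta c_N,\qquad\iint|\Gamma||F-W^3|\lesssim\eta^2(\cE/N)^{1/4}.
\]
\end{lem}

\begin{proof}
We have $\|\Gamma\|_{L^aL^4}\lesssim N^{1/4-1/a}$ and $\|\Gamma\|_{\cY^4}\lesssim N^{1/4}$. So $\iint|\Gamma Vu|\le C_VN^{-1/2}\cE^{1/4}$, and by \eqref{size},
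\[\iint|\Gamma||U|^3\lesssim(\cE/N)^{3/4},\qquad\iint|\Gamma||W|^3\lesssim\eta^3.\]
H\"older's inequality gives the second claim. Next, \eqref{bil} gives $\iint|\Gamma||W_{>N}|^3\lesssim\eta^2c_N$. Splitting at frequency $N_0$ and using \eqref{bern},
\[N^{-1/4}\|W_{\le N}\|_{L^\infty L^4}\lesssim c^{1/2}+\min(\eta,c_N).\]
Thus $\iint|\Gamma||W_{\le N}|^3\lesssim c^{3/2}+\eta^2c_N$, and the first claim follows.
\end{proof}

\subsection{Almost conservation of energy}

\begin{lem}\label{energy}
On every time slice and every cone, $\cF_\psi(v)\lesssim\eta\cE$.
\end{lem}

\begin{proof}
We begin at $t=0$. Let $s\in\{\frac34,1\}$. By \eqref{data}, $\|Iu_{lin}[0]\|_{\cH^s}\lesssim\eta cN_0^{s-1/2}$. The two components of $I(u-u_{lin})[0]$ are linear combinations of $\int D^{-1}m_\pm(t,D)F\,dt$ and of $\int m_\pm(t,D)F\,dt$, respectively, where
\[
m_\pm(t,\lambda)=\int_0^{\sgn(t)\infty}N_0\check\chi(N_0(t+t'))e^{\pm it'\lambda}dt' .
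\]
For $t\ne0$ and $j=0,1$ we have $|\partial_t^jm_\pm|\lesssim N_0^j\jp{N_0t}^{-4}\min(1,N_0/\lambda)$. Since $H^{3/4}\subset L^4$, the function $\Gamma=N_0^{1/2-s}D^{s-1}m_\pm(t,D)g$ satisfies the hypothesis of Lemma \ref{zero} with $N=N_0$ whenever $\|g\|_{L^2}\le1$. By duality, $\|v[0]\|_{\cH^s}\lesssim\eta cN_0^{s-1/2}$. Hence $\cF_0(v)\lesssim\eta^2\cE$.

Put $\ell=u_{\le N_0/32}$ and $h=u-\ell$. Then $v=\ell+Ih$ and $I(\ell^3)=\ell^3$. So $\Box v+v^3=\cN_1+\cN_2-I(Vu)$, where
\[
\cN_1=3\ell^2Ih-3I(\ell^2h),\qquad\cN_2=3\ell(Ih)^2+(Ih)^3-I(3\ell h^2+h^3).
\]
If $\|g\|_{\cY^4}\lesssim\cE^{1/4}$, then \eqref{bil} and \eqref{tail} give
\[
\|gh\|_2\lesssim c^{3/2},\qquad\iint|g||h|^3\lesssim N_0^{-1}+\sum_{M\ge N_0/16}\Big(\frac\cE M\Big)^{1/4}c_M^3\lesssim c^{7/2}.
\]
In the second estimate we paired $g$ with the factor $W_M$ of highest frequency and put the other two factors in $L^4$. By \eqref{size}, these bounds apply to all time translates of $\ell$ and of $N_0^{-1}v_t$. Therefore
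\[
\iint|\cN_2v_t|+|\cN_1\partial_tIh|\lesssim N_0c^3=c\,\cE .
\]

It remains to treat $\cN_1\ell_t$, which has only one high frequency factor. The commutator $\cN_1$ sees only the frequencies $\frac78N_0\le|\tau|\le3N_0$ of $h$. So we may replace $h$ in it by a projection $h'$ with spectrum in $\frac34N_0\le|\tau|\le4N_0$ and $\|h'\|_4\lesssim c$. Then $\cN_1\ell_t$ has frequency $N_0$. It is therefore the time derivative of $N_0^{-1}\gamma*(\cN_1\ell_t)$, for some $\gamma$ with $\|\gamma\|_{L^1}\lesssim1$. Its contribution to \eqref{flux} thus consists of integrals over parts of cones and time slices. On each of these, H\"older's inequality and \eqref{bern} give the bound $\cE^{3/4}N_0^{1/4}c=c^{1/2}\cE$.

Altogether $\cF_\psi(v)\lesssim\eta\cE+C_V\cE^{1/4}\|v_t\|_{L^\infty L^2}$. The last term is absorbed by first taking the supremum over time slices.
\end{proof}

\subsection{The scattering norm}

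\begin{lem}\label{S}
$\|u\|_4\lesssim N_0$.
\end{lem}

\begin{proof}
Let $S=\|u\|_4$; we may assume $S\ge N_0$. Since $v$ has been smoothed only in time, we first remove an elliptic part. Put $J=(N_0^2-\Delta)^{-1}$, $v_2=-JI(F-\ell^3)$ and $v_1=v-v_2$. From $\Box v=-IF$ we get
\begin{equation}\label{v1}
v_1=J\big[(N_0^2-\partial_t^2)v-\ell^3\big],\qquad\Box v_1+\ell^3=(N_0^2-\partial_t^2)v_2 .
\end{equation}
The kernel of $J$ is $e^{-r\sqrt{N_0^2+1}}/(4\pi\sinh r)$. By Young's inequality and its weak form, $N_0^2J$ and $N_0\nabla J$ are bounded on every $L^a$, the operators $N_0J$ and $\nabla J$ are bounded from $L^{12/7}$ to $L^4$, and $N_0^{1/2}J$ is bounded from $L^{4/3}$ to $L^4$.

We have $\|h\|_4\lesssim1$, and $\|\ell^2\|_{L^\infty L^3}\lesssim N_0$ by Lemma \ref{energy}. Also $I$ maps $L^{4/3}_t$ to $L^4_t$ with norm $O(N_0^{1/2})$. Using $|u^3-\ell^3|\lesssim\ell^2|h|+|h|^3$, \eqref{pot} and \eqref{v1}, we obtain
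\[
\|v_2\|_4\lesssim1,\qquad\|\nabla v_1\|_4\lesssim N_0S .
\]
Consequently $\|u-v_1\|_4+\|v_1-\ell\|_4\lesssim1$, and
\[
\|\Box v_1+v_1^3\|_{4/3}\lesssim\|v_1^3-\ell^3\|_{4/3}+\|F-\ell^3\|_{4/3}\lesssim S^2 .
\]
Since $v_2[\cdot]\in L^{4/3}(\R;\cH^1)$, there are times tending to $\pm\infty$ at which $\|v_1[t]\|_{\cH^1}^2\lesssim N_0$. Lemma \ref{mor}, applied to $v_1$, now gives $S^4\lesssim N_0+N_0S^3$.
\end{proof}

\subsection{Closing the bootstrap}
By \eqref{duh}, we have a new decomposition $u=\tilde U+\tilde W$, where
\[
\tilde W=P_{>L}\big[w-T(F-U^3)\big],\qquad\tilde U=u_{\le L}-P_{>L}T(U^3).
\]

\emph{The rough part.} Lemma \ref{energy} gives $\|Iu^\pm[0]\|_{\cH^1}^2\lesssim\eta\cE$. Since $w=\frac12(u^++u^-)$, it follows that
\begin{equation}\label{wN}
\|w_N[0]\|_{\cH^{1/2}}\lesssim\eta^{1/2}c_N
\end{equation}
for $N<N_0$. For $N\ge N_0$, the term $u_{lin}$ obeys \eqref{wN} by \eqref{data}. To estimate $w-u_{lin}$ we must bound $\iint\sgn(t)\phi F$, where $\phi$ is a free wave of unit $\cH^{1/2}$ norm with spectrum in $N/2\le|\tau|\le2N$. Write
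\[
\sgn(t)\phi=\phi\,P_{\le N/8}\sgn+\Gamma .
\]
The first term has frequency $N$ and $X_N$ norm $O(1)$, so Lemma \ref{multi} and \eqref{tail} apply to it. The second satisfies $|\Gamma|\lesssim\jp{Nt}^{-2}|\phi|$, so Lemma \ref{zero} applies to it by \eqref{bern}. This proves \eqref{wN} for all $N\ge L$. Lemmas \ref{ws}(1) and \ref{multi} then give
\begin{equation}\label{Wnew}
\|\tilde W_N\|_{X_N}+N^{-1/2}\cG(\tilde W_N)\lesssim\eta^{1/2}c_N .
\end{equation}

For the $L^4$ norm, we estimate the contributions of $W^3$ to $w_{>N_0/2}$ and to $T(F-U^3)$ directly by \eqref{str}; they are $O(\eta^3)$. The wave $P_{>N_0/2}u_{lin}$ is $O(\eta^2)$ by \eqref{data}. We sum everything else over $N$, using the second estimates of Lemmas \ref{multi} and \ref{zero}. This gives at most a constant times
\[
\sum_{L\le N<N_0}c_N+\sum_{N\ge L}(\eta c_N+\eta^2)(\cE/N)^{1/4}\lesssim\eta^2 .
\]
Hence $\|\tilde W\|_\cX\lesssim\eta^{1/2}$.

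\emph{The analytic part.} By Lemmas \ref{energy} and \ref{S},
\[\|u_{\le L}\|_\cA\lesssim\|v\|_{\cY^4}\lesssim(\eta\cE)^{1/4}.\]
Let $\phi_k=\Pi_kP_{>L}T(U^3)$. Then $\phi_0=0$, and for $k\ne0$ the function $\phi_k$ has frequency $N=|k|L$. We apply Proposition \ref{log} with $K=e^{8|k|}\log N_0$. Observe that
\[
\frac{\log K}N\lesssim\frac{\log\log N_0}L=\frac{\eta^4}\cE .
\]
If $|k|\ge\log N_0$, then $K\ge N$ and the last term of \eqref{logest} is absent. Otherwise $\phi_k=\Pi_k(\tilde W-v_{>L})$, so $\cG(\phi_k)\lesssim\cE^{1/2}$ by \eqref{Wnew} and Lemma \ref{energy}. In either case
\[
\|\phi_k\|_{\cY^4}\lesssim\eta^2\cE^{-1/2}\|\Pi_k(U^3)\|_{\cY^{4/3}}+\eta\,\cE^{1/4}e^{-2|k|}.
\]
Multiply by $e^{|k|}$ and sum using \eqref{alg}. We get $\|\tilde U\|_\cA\lesssim(\eta\cE)^{1/4}$. Lemma \ref{energy} also gives $\|v\|_{L^\infty L^4}\lesssim(\eta\cE)^{1/4}$. This proves \eqref{boot}, and with it Proposition \ref{core}.\qed

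\section{Global well-posedness and scattering when $d\ge4$}

All functions in this section are radial. Let $N\ge2$ and $\cB=\{r\le1/N\}$. We place the interactions inside $\cB$ in the rough part of the solution, and those outside $\cB$ in the part with finite energy.

\begin{lem}\label{radlin}
Suppose that $\Box w=G$ is supported in $\R\times\cB$ and that $\mathbf 1_{D\le N}w[0]=0$. For $2\le a<\infty$ and $r>0$,
\[
\|w(\cdot,r)\|_{L^a_t}\lesssim_a\frac{1+r}{\sinh^\rho r}N^{-1/a}\big(\|w[0]\|_{\cH^{1/2}}+\|G\|_{q'}\big).
\]
\end{lem}

\begin{proof}
The spherical functions and the Plancherel density satisfy the standard bounds
\[|\varphi_\lambda(r)|\lesssim(1+r)(\jp\lambda\sinh r)^{-\rho},\qquad|\mathbf c(\lambda)|^{-2}\lesssim\lambda^2\jp\lambda^{d-3};\]
see \cite{Ion,AP}. Apply Plancherel's theorem in $t$ to the spherical inversion formula, with $\tau=\sqrt{\lambda^2+\rho^2}$, and then Sobolev embedding in $t$. This gives
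\[
\|(e^{itD}f)(r)\|_{L^a_t}\lesssim(1+r)(\sinh r)^{-\rho}\|f\|_{H^{1/2-1/a}},
\]
which handles $w[0]$. By H\"older's inequality on $\cB$, Sobolev embedding and \eqref{str},
\[\|e^{itD}f\|_{L^q(\R\times\cB)}\lesssim N^{-1/a}\|f\|_{H^{1/2+1/a}}.\]
By duality, $\|\int D^{-1}e^{-itD}G\,dt\|_{H^{1/2-1/a}}\lesssim N^{-1/a}\|G\|_{q'}$. Since $q'<a$, the Christ--Kiselev lemma \cite{CK} gives the estimate for the Duhamel term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $d\ge4$]
Write $F(u)=|u|^{p-1}u$, and let $\eta$ be small in terms of $d$. Put $v[0]=\mathbf 1_{D\le N}u[0]$ and $w[0]=u[0]-v[0]$. As $N\to\infty$ we have $\|v[0]\|_{\cH^1}^2=o(N)$. Moreover $\|f\|_{L^q}^q\lesssim\|f\|_{H^{1/2}}^{q-2}\|f\|_{H^1}^2$. So we can fix $N$ with
\[
\|w[0]\|_{\cH^{1/2}}\le\eta^2,\qquad\|v[0]\|_{\cH^1}^2+\|v(0)\|_{L^q}^q\le\eta^4N .
\]
For data in $\cH^{1/2+\epsilon}$, we can take $N$ polynomial in the norm.

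Let $[0,t_2]$ lie in the interval of existence. With $\omega$ as in Lemma \ref{radmor}, define $v$ by
\[
\Box v+\mathbf 1_\cB\,\omega F(v)=-\mathbf 1_{\cB^c}F(u).
\]
The right side is in $L^\infty L^2$, since radial $H^{1/2}$ functions lie in $L^{2p}(\cB^c)$. On $\cB$, the radial Sobolev inequality gives $\omega|v|^{p-1}\lesssim_Nr^{-1}\|v\|_{H^1}^{p-1}$. By Hardy's inequality, the nonlinearity is locally Lipschitz from $H^1$ to $L^2$. Thus the energy inequality produces a finite energy solution $v$ on $[0,t_2]$. With $w=u-v$,
\begin{gather*}
\Box w=G:=\mathbf 1_\cB\big(\omega F(v)-F(u)\big),\\
\Box v+\omega F(v)=\cN:=\mathbf 1_{\cB^c}\big(F(v)-F(u)\big).
\end{gather*}

Let $\cM$ be as in Lemma \ref{radmor}, and assume that on $[0,t_2]$
\begin{equation}\label{radboot}
\cM\le\eta^2N,\qquad\|w\|_q\le\eta .
\end{equation}
Since $\omega\coth r\ge N$ on $\cB$, Lemma \ref{radmor} gives $\iint_\cB|v|^q\lesssim\eta^2$. Hence $\|G\|_{q'}\lesssim\eta'$, where $\eta'=\eta^{2p/q}$ satisfies $\eta^2\le\eta'\ll\eta$. By \eqref{str}, $\|w\|_q\lesssim\eta'$.

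For $r\ge1/N$, integrating $\partial_r|v|^{(q+2)/2}$ from $r$ to $\infty$ gives
\[|v|^{p-1}\lesssim N^{2/d}(\sinh r)^{-2+2/d}.\]
Now use $|\cN|\lesssim|v|^{p-1}|w|+|w|^p$ and Lemma \ref{radlin} with $a=2$ and $a=2p$. Since $2/d\le1/2$ and $N\sinh r\ge1$, we find
\[
\sinh^\rho r\,\|\cN(\cdot,r)\|_{L^2_t}\lesssim\eta'(1+r)^p(\sinh r)^{-3/2}.
\]
Thus $\|\cN\|_{L^2(r\sim R)}\lesssim\eta'R^{-1}$ for $1/N\le R\le1$, and $\|e^r\cN\|_{L^2(r\ge1)}\lesssim\eta'$. On the other hand, by Lemma \ref{radmor} the function $g=|\partial v|+|v|\coth r$ satisfies $\|g\|_{L^2(r\sim R)}^2\lesssim R\cM$ and $\|e^{-r}g\|_{L^2(r\ge1)}^2\lesssim\cM$. Summing over dyadic $R$ and using the energy identity,
\[
\cM\lesssim\eta^4N+\iint|\cN|g\lesssim\eta^4N+\eta'(N\cM)^{1/2}\lesssim\eta'\eta N .
\]
Both bounds in \eqref{radboot} have improved, so by continuity they hold on the whole forward interval of existence. Lemma \ref{radmor} then gives $\|u\|_q^q\lesssim N$ there. Negative times are identical.
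\end{proof}

\section{Directions for future investigation}

1. \emph{Non-radial data for $d\ge4$.} Section 5 uses that the cube of a low frequency function has low frequency. For a non-polynomial power, low frequencies force high frequencies directly, and we have not been able to control this effect without symmetry.

2. \emph{Uniform bounds.} We expect that $\|u\|_q$ is bounded by a function of $\|u[0]\|_{\cH^{1/2}}$ alone, as in the radial Euclidean case \cite{Dod3}. On $\HH^3$, a proof by concentration compactness would need a profile decomposition that accounts for Lorentz boosts at small scales.

\end{document}
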